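\documentclass[10pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]
\newcommand{\e}{\varepsilon}
\newcommand{\T}{\mathbb T}
\newcommand{\X}{\mathcal X}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\sm}{\mathsf m}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{H\"ormander Properties of Deterministic Fast--Slow Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a H\"ormander theorem for smooth maps in which a slow variable on a closed manifold is driven by, and acts back on, an expanding circle map. The slow variable moves by $\e$ at each step and its averaged drift vanishes, so it approaches a diffusion after $\e^{-2}$ steps. Under the weak H\"ormander condition for this diffusion, the transfer operator regularizes densities uniformly in $\e$, up to a stretched exponentially small remainder. Its powers converge to the diffusion semigroup in operator norm on Sobolev spaces, at the optimal rate $\e$. This gives an invariance principle in total variation and a local limit theorem in which only the initial condition is random. If the diffusion has a single invariant law, then for every small $\e$ the map has a unique physical measure. This measure has a regular density and mixes exponentially at rate $\e^2$.
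\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Context}

A degenerate diffusion has smooth transition densities when the brackets of its vector fields span the tangent space \cite{H}. A basic question is which discrete dynamics inherit this smoothing from their diffusion limit. For recursions
\begin{equation}\label{eq:scheme}
X_{n+1}=\psi(X_n,\e Z_n,\e^2),
\end{equation}
Rey \cite{Rey} proves regularization estimates that are uniform in the step $\e^2$ under a weak H\"ormander condition, and deduces an invariance principle in total variation. Earlier results cover Gaussian Euler schemes \cite{BT} and elliptic schemes \cite{BR}. In all of them the $Z_n$ are independent and their laws have an absolutely continuous component. Each step thus supplies a new variable in which to integrate by parts.

In the models from which diffusions are derived in physics, there is no such supply. The noise is a function of a fast chaotic variable, and that variable feels the slow one. We study the standard model of this kind: a smooth map of $M\times\T$, with $M$ a closed manifold and $\T$ the circle, which in coordinates reads
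\begin{equation}\label{eq:intro}
X_{n+1}=X_n+\e v(X_n,Y_n)+O(\e^2),\qquad Y_{n+1}=T_{X_n}(Y_n)+O(\e).
\end{equation}
The circle maps $T_x$ are expanding, and $v(x,\cdot)$ is centered for the invariant density of $T_x$. A special case is \eqref{eq:scheme} with $Z_n=\zeta(2^nY_0)$, where a single real number generates all the noise.

Weak convergence of such systems to diffusions is known as deterministic homogenization. See \cite{D04,D05}, the latter with full coupling, the rough path approach of \cite{KM,CFKMZ}, and \cite{AM} for rates in the Prokhorov metric. These theorems concern a bounded interval of diffusive time and give no control on densities. In particular they do not tell how many physical measures the map has for a fixed $\e$, or how fast it mixes.

Those questions have been answered in other regimes. For $M=\T$ and an averaged drift with nondegenerate zeros, De Simoi and Liverani \cite{DL1,DL2} obtain local limit theorems and, when the central Lyapunov exponent is negative, quantitative mixing. On the two-torus, Tsujii \cite{Ts} proves generic finiteness of physical measures, Castorrini and Liverani \cite{CL} prove quasi-compactness on Sobolev spaces with bounds that deteriorate as $\e\to0$, and Castorrini and Fernando \cite{CF} treat twisted transfer operators. Exponential mixing for compact group extensions, where the slow motion is isometric, goes back to Dolgopyat \cite{D02}. The centered regime \eqref{eq:intro} is the one that arises in models of energy transport \cite{Li}.

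We show that in this regime H\"ormander's condition suffices, in every slow dimension and with full coupling. Let $\cL_\e$ be the operator that sends the density of $(X_n,Y_n)$ to that of $(X_{n+1},Y_{n+1})$. Our first result is the estimate
\begin{equation}\label{eq:introreg}
\|\cL_\e^nu\|_{H^s}\le C\|u\|_{L^1}+\exp(-\e^{-\gamma})\|u\|_{H^s},\qquad n\e^2\ge1,
\end{equation}
with $C$ and $\gamma>0$ independent of $\e$. The second is that $\cL_\e^n$ is within $O(\e)$ of the diffusion semigroup in operator norm. The spectral theory of the diffusion then passes to the map. If the diffusion has a single invariant law, the map has a unique physical measure, the densities of the two differ by $O(\e)$ in $\mathcal C^k$, and correlations decay like $\exp(-c\e^2n)$. We assume nothing about Lyapunov exponents and make no genericity assumption beyond the bracket condition. To our knowledge these conclusions are new for \eqref{eq:intro} even when $M=\T$ and the limit is elliptic.

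The proof replaces Malliavin calculus by an energy identity. At each step, the transfer operator loses the variance of the density among the inverse branches. We show that this loss confines high frequencies to the covectors that annihilate the noise. The same identity gives a Fokker--Planck inequality for the distribution of energy on the unit cotangent bundle, and the bracket condition makes the two facts incompatible. All high frequencies are treated at once, whether they lie below or above $\e^{-1}$.

Several ingredients have known ancestors. We use Gordin's martingale decomposition \cite{Go} and correctors in the manner of \cite{PSV}. The distribution of energy is a quantitative form of G\'erard's microlocal defect measure \cite{Ge}. The confinement step plays the role of non-integrability in \cite{D02} and of transversality in \cite{Ts}, and the bracket step is an analytic counterpart of Norris's lemma \cite{N}. Microlocal methods were applied to partially expanding maps by Faure \cite{F}, and pseudodifferential energies to independent random diffeomorphisms by DeWitt and Dolgopyat \cite{DD}.

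\subsection{Organization of the paper}
Section \ref{sec:main} states the hypotheses and results. Section \ref{sec:energy} sets up the calculus and derives the results from two estimates: a bound on Sobolev norms (Theorem \ref{th:sob}) and a bound on the energy carried by high frequencies (Theorem \ref{th:high}). Both are proved in Section \ref{sec:est}. Three elementary lemmas are proved in the Appendix.

\subsection{Notations}
The manifold $M$ is closed, connected and Riemannian, $\T=\mathbb R/\mathbb Z$, and $\X=M\times\T$ has the product metric and total volume one. Adjoints and $\ip{\cdot}{\cdot}$ refer to $L^2(\X)$. We set $\Lambda=(1-\Delta)^{1/2}$, and $\|u\|_s=\|\Lambda^su\|_{L^2}$ is the norm of $H^s=H^s(\X)$. Sobolev indices are integers. Functions on $M$ are regarded as functions on $\X$, and
\[
Eu(x)=\int_\T u(x,y)\dd y,\qquad u^\perp=u-Eu.
\]
Then $\|u^\perp\|_s\le\|\partial_yu\|_s$. The constants $C<\infty$, $\gamma\in(0,1)$ and $\theta\in(0,1)$ may change from line to line. They may depend on the system and on $s$, but never on $\e$, $n$ or $u$. Every statement is made for $\e>0$ below a threshold with the same dependence as the constants.

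\section{Main results}\label{sec:main}
\subsection{A class of fast--slow maps}

Let $F_\e:\X\to\X$ be jointly $\mathcal C^\infty$ in $\e\in[0,1]$ and in the point, and write $(X_n,Y_n)=F_\e^n(X_0,Y_0)$. The transfer operator $\cL=\cL_\e$ is defined by $\ip{\cL u}{g}=\ip{u}{g\circ F_\e}$.

\medskip\noindent\textbf{Hypothesis on the fast motion.}
\begin{enumerate}[label=$\mathbf A_1$.]
\item $F_0(x,y)=(x,T_xy)$, where $T':=\partial_yT_x>1$ and each $T_x$ preserves Lebesgue measure.
\end{enumerate}
The last requirement is only a choice of coordinate. A smooth family of expanding circle maps has positive invariant densities that are jointly smooth in $(x,y)$. Taking their distribution functions as the new fast coordinate makes Lebesgue measure invariant, and then $T'>1$ holds automatically.

We write $Ku=u\circ F_0$. Thus $K^*K=I$ and $\cL_0=K^*$. These operators act on each circle $\{x\}\times\T$ separately, so they also act on functions of $y$ with values in $T_xM$. On $H^j(\T)$, $j\ge1$, the operator $\cL_0$ has a spectral gap, uniformly in $x$ \cite{Ba}. Differentiating in $x$ by means of \eqref{eq:comm} below shows that for each $s$ there is $s'$ with
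\begin{equation}\label{eq:gap}
\|\cL_0^nu^\perp\|_s\le C\theta^n\|u\|_{s'}.
\end{equation}
Hence $\cR=\sum_{n\ge0}\cL_0^n(I-E)$ is continuous on $\mathcal C^\infty(\X)$, and $(I-\cL_0)\cR=I-E$.

\medskip\noindent\textbf{Hypothesis on the slow motion.} Let $v(x,y)\in T_xM$ be the derivative at $\e=0$ of the first component of $F_\e(x,y)$.
\begin{enumerate}[label=$\mathbf A_2$.]
\item $\int_\T v(x,y)\dd y=0$ for every $x\in M$.
\end{enumerate}
With $\chi=\cR\cL_0v$ we have the decomposition
\begin{equation}\label{eq:gordin}
v=m+K\chi-\chi,\qquad \cL_0m=0.
\end{equation}
For each $y$, $m_y=m(\cdot,y)$ is a vector field on $M$. For $\xi\in T_x^*M$, the number $\int(\xi\cdot m)^2\dd y$ is the Green--Kubo variance of $\xi\cdot v(x,\cdot)$. It vanishes exactly when this function is a coboundary for $T_x$.

\medskip\noindent\textbf{The limiting diffusion and the H\"ormander property.} On smooth functions, expand $\cL_\e=\cL_0+\e\cL^{(1)}+\e^2\cL^{(2)}+O(\e^3)$. The homogenized generator $\cA$ is defined by
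\begin{equation}\label{eq:gen}
\cA^*\varphi=E\big(\cL^{(2)}+\cL^{(1)}\cR\cL^{(1)}\big)\varphi,\qquad\varphi\in\mathcal C^\infty(M).
\end{equation}
By Lemma \ref{lem:normal} there is a smooth vector field $V_0$ on $M$ such that
\begin{equation}\label{eq:squares}
\cA=V_0+\frac12\int_\T m_y^2\dd y .
\end{equation}
The integral is the sum of the squares of the real Fourier coefficients of $y\mapsto m_y$, and these decay rapidly. So $\cA$ generates a diffusion that comes from a smooth stochastic flow \cite{Ku}. Its semigroup $P_t$ and the adjoint $P_t^*$ act continuously on $\mathcal C^\infty(M)$, uniformly for bounded $t$. We put $\cP_t=P_t^*E$. Finally, let
\[
\mathbf V^{(0)}=\{m_y:y\in\T\},\qquad
\mathbf V^{(k+1)}=\mathbf V^{(k)}\cup\{[V_0,W],\,[m_y,W]:W\in\mathbf V^{(k)},\ y\in\T\}.
\]
\begin{enumerate}[label=$\mathbf A_3$.]
\item The fields in $\bigcup_k\mathbf V^{(k)}$ span $T_xM$ at every $x\in M$.
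\end{enumerate}
This is the weak H\"ormander condition: brackets with the drift are allowed.

\subsection{A regularization property}

\begin{theorem}\label{th:reg}
Assume $\mathbf A_1$, $\mathbf A_2$, $\mathbf A_3$, and let $s\ge1$. There are $C,\gamma>0$ such that, for every $u\in H^s$ and every $n$ with $t=n\e^2\ge\e^\gamma$,
\begin{equation}\label{eq:reg}
\|\cL^nu\|_s\le C(1+t^{-C})\|u\|_{L^1}+\exp(-\e^{-\gamma})\|u\|_s .
\end{equation}
\end{theorem}

Some remainder is unavoidable in \eqref{eq:reg}, because $F_\e^n$ is a local diffeomorphism and does not remove singularities.

\subsection{An invariance principle}

\begin{theorem}\label{th:inv}
Assume $\mathbf A_1$ and $\mathbf A_2$. Fix $0<t_0<t_1$, on which the constants may depend, and let $t=n\e^2\in[t_0,t_1]$.
\begin{enumerate}[label=\textbf{\Alph*.},ref=\Alph*]
\item\label{it:A} For every $s\ge0$ there is $s'$ such that $\|\cL^nu-\cP_tu\|_s\le C\e\|u\|_{s'}$.
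\item\label{it:B} Assume also $\mathbf A_3$. There is $s_0\geq1$ such that, for every $s\ge s_0$,
\begin{equation}\label{eq:norm}
\|\cL^n-\cP_t\|_{H^s\to H^s}\le C\e .
\end{equation}
\item\label{it:C} Under the hypotheses of \ref{it:B},
\begin{equation}\label{eq:llt}
\|\cL^nu-\cP_tu\|_s\le C\e^\gamma\|u\|_{L^1}+C\exp(-\e^{-\gamma})\|u\|_s .
\end{equation}
\end{enumerate}
\end{theorem}

Part \ref{it:A} gives convergence in total variation at rate $\e$ for smooth initial densities, with no bracket condition. Part \ref{it:C} is a local limit theorem. It allows $u$ to be a bump of radius $\exp(-\e^{-\gamma/2})$ around an arbitrary point $(x,y)$. The density of $(X_n,Y_n)$ then converges in $H^s$ to the transition density of the diffusion started at $x$. Part \ref{it:B} gives access to infinite times.

\begin{theorem}\label{th:long}
Assume $\mathbf A_1$, $\mathbf A_2$, $\mathbf A_3$, and let $s\ge s_0$.
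\begin{enumerate}[label=\textbf{\Alph*.},ref=\Alph*]
\item Suppose that the diffusion has a unique invariant law, and let $\rho$ be its density. Then $F_\e$ has a unique absolutely continuous invariant probability measure, and Lebesgue almost every orbit equidistributes for it. Its density $\rho_\e$ satisfies, for all $n\ge0$,
\begin{equation}\label{eq:mix}
\|\rho_\e-\rho\|_s\le C\e,\qquad
\Big\|\cL^nu-\rho_\e\int u\Big\|_s\le Ce^{-\gamma\e^2n}\|u\|_s .
\end{equation}
Moreover, \eqref{eq:norm} and \eqref{eq:llt} hold uniformly for $t\in[t_0,\infty)$.
\item Let $L>0$ be such that no eigenvalue of $\cA^*$ has real part $-L$. For small $\e$, the spectrum of $\cL_\e$ on $H^s$ in $\{|z|\ge e^{-L\e^2}\}$ consists of finitely many eigenvalues $z_j(\e)$. The numbers $\e^{-2}\log z_j(\e)$ converge, with algebraic multiplicities, to the eigenvalues of $\cA^*$ with real part greater than $-L$.
\end{enumerate}
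\end{theorem}

\begin{remark}
By the support theorem, the invariant law of the diffusion is unique if the $m_y$ and their brackets already span. Theorem \ref{th:long} therefore applies whenever no $\xi\cdot v(x,\cdot)$ with $\xi\ne0$ is a coboundary. Our results do not contain those of \cite{Rey}, which allow time dependence, unbounded coefficients and a bracket condition at the starting point only. We also make no claim for invertible fast dynamics.
\end{remark}

\begin{example}
\begin{enumerate}[leftmargin=*]
\item Consider \eqref{eq:scheme} on a torus, with $\psi(x,0,0)=x$, $Z_n=\zeta(2^nY_0)$ and $\zeta^i(y)=\sqrt2\cos(2\pi(2i-1)y)$. Then $\cL_0\zeta=0$ and $m_y=\sum_i\zeta^i(y)\partial_{z^i}\psi(\cdot,0,0)$. The diffusion is the same as for independent normalized noise, and $\mathbf A_3$ is its usual weak H\"ormander condition.
\item For $X_{n+1}=X_n+\e\sqrt2\cos(2\pi2^nY_0)$, the third cumulant of $X_n-X_0$ equals $3(n-1)\e^3/\sqrt2$. The first Fourier coefficient of the law is then perturbed at order $\e$, so the rate in \eqref{eq:norm} is optimal.
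\item Let $x=(q,\phi)$ be a position in $\T^2$ and a heading. Set
\[
F_\e(q,\phi,y)=\big(q+\e^2(\cos\phi,\sin\phi),\ \phi+\e\omega(x,y),\ T_xy\big),
\]
where each $\omega(x,\cdot)$ is centered and is not a coboundary. The $m_y$ are multiples of $\partial_\phi$, and $V_0=\cos\phi\,\partial_{q^1}+\sin\phi\,\partial_{q^2}$ modulo $\partial_\phi$. Condition $\mathbf A_3$ holds, but only through the drift. The diffusion is controllable, so all the results apply.
\end{enumerate}
\end{example}

\section{An energy approach to prove smoothing properties}\label{sec:energy}

Hypotheses $\mathbf A_1$ and $\mathbf A_2$ are in force from now on.

\subsection{A calculus for one step of the map}

\noindent\textbf{Normal form.} Since $F_0$ is a covering map, $F_\e=F_0\circ\Phi_\e$ for a smooth family of diffeomorphisms with $\Phi_0=\mathrm{id}$. There are vector fields $\sm=v+\mu\,\partial_y$ and $\mathsf b=b+\mu'\partial_y$ on $\X$, with $b$ tangent to $M$, such that
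\[
g\circ\Phi_\e=g+\e\,\sm g+\e^2(\tfrac12\sm^2+\mathsf b)g+O(\e^3).
\]
We put $b_y=b(\cdot,y)$ and $h=-\cR\cL_0\dv\sm$. Note that $E\dv\sm=0$ by $\mathbf A_2$.

\begin{lemma}\label{lem:normal}
After conjugating $F_\e$ by a smooth family of diffeomorphisms equal to the identity at $\e=0$, we may assume that $v=m$. This changes neither $m$ nor $\cA$. When $v=m$, \eqref{eq:squares} holds with
\begin{equation}\label{eq:V0}
V_0=\int_\T\big(b_y+(h-\tfrac12\partial_y\mu)\,m_y\big)\dd y .
\end{equation}
\end{lemma}

We assume $v=m$ until further notice.

\medskip\noindent\textbf{Dissipation and fast derivative.} Let $G=G_\e$ be the transfer operator of $\Phi_\e$, so that $\cL=K^*G$. For a smooth function $u_0$ we set
\[
u_n=\cL^nu_0,\qquad r_n=Gu_n-Ku_{n+1},\qquad w_n=\e^{-1}\partial_yu_n .
\]
The function $r_n$ measures how much $Gu_n$ varies among the inverse branches. By construction
\begin{equation}\label{eq:step}
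Gu_n=Ku_{n+1}+r_n,\qquad K^*r_n=0,\qquad \|u_{n+1}\|_s+\|r_n\|_s\le C\|u_n\|_s .
\end{equation}
Write $\partial_yG=G(\partial_y+\e D)$. Then $D=D_\e$ is a smooth family of first-order differential operators, with $D_0=[\partial_y,\sm^*]$. Differentiating \eqref{eq:step} gives
\begin{equation}\label{eq:dstep}
G(w_n+Du_n)=T'Kw_{n+1}+\e^{-1}\partial_yr_n .
\end{equation}
Let $p=1/T'$. By duality one checks that
\begin{equation}\label{eq:comm}
\partial_y\cL_0g=\cL_0\partial_y(pg),\qquad
\mathrm d_x\cL_0g=\cL_0\big(\mathrm d_xg-\partial_y(p\,g\,\mathrm d_xT)\big).
\end{equation}

\begin{lemma}\label{lem:w}
For $s\ge1$,
\begin{equation}\label{eq:w}
\|w_n\|_{s-1}\le C\theta^n\|w_0\|_{s-1}+C\sum_{k<n}\theta^{n-k}\big(\|Du_k\|_{s-1}+\e^{-1}\|r_k\|_{s-1}\big).
\end{equation}
Consequently, for every $N$,
\begin{equation}\label{eq:wsum}
\e^2\sum_{n\le N}\|w_n\|_{s-1}^2\le C\|\partial_yu_0\|_{s-1}^2+C\e^2\sum_{n<N}\|Du_n\|_{s-1}^2+C\sum_{n<N}\|r_n\|_{s-1}^2 .
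\end{equation}
\end{lemma}

We also need a bound on the displacement of the slow variable.

\begin{lemma}\label{lem:disp}
If $0<t=n\e^2\le1$ and $R>0$, then $\vol\{\operatorname{dist}(X_n,X_0)>R\}\le C\exp(-\gamma R/\sqrt t)$.
\end{lemma}

\subsection{Sobolev norms}

The first key estimate does not use the bracket condition.

\begin{theorem}\label{th:sob}
For $s\ge0$ and $N\le\e^{-2}$,
\begin{equation}\label{eq:sob}
\max_{n\le N}\|u_n\|_s^2+\sum_{n<N}\|r_n\|_s^2\le C\|u_0\|_s^2 .
\end{equation}
If $s\ge1$, then also $\e^2\sum_{n\le N}\|w_n\|_{s-1}^2\le C\|u_0\|_s^2$.
\end{theorem}

\subsection{High frequencies}

The second key estimate says that a function which oscillates rapidly in $x$ loses its energy in a short diffusive time.

\begin{theorem}\label{th:high}
Assume $\mathbf A_3$. Let $s\ge1$, $N\le\e^{-2}$ and $\|u_0\|_s\le1$. Then
\begin{equation}\label{eq:high}
\e^2\sum_{n<N}\|u_n\|_s^2\le C\vartheta^\gamma,\qquad\text{where }\ \vartheta=\e+\|u_0\|_{s-1}+\|\partial_yu_0\|_{s-1}.
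\end{equation}
\end{theorem}

\subsection{Proof of the main results}

By density it is enough to consider smooth $u$.

\begin{proof}[Proof of Theorem \ref{th:reg}]
The conjugation of Lemma \ref{lem:normal} and its inverse act isometrically on $L^1$ and with uniformly bounded norm on $H^s$. Up to decreasing $\gamma$, we may therefore assume $v=m$.

Let $\|u\|_s=1$ and $\e\le t=n\e^2\le1$. Take $n_0$ of order $\log(1/\e)$ with $\theta^{n_0}\le\e$. By \eqref{eq:w} and \eqref{eq:sob}, the function $\cL^{n_0}u$ has bounded $H^s$ norm, and its parameter $\vartheta$ is at most $C(\e+\|u\|_{s-1})$. By \eqref{eq:sob} again, $\|\cL^nu\|_s\le C\|\cL^ku\|_s$ for $n_0\le k<n$. Theorem \ref{th:high} therefore gives
\[
t\,\|\cL^nu\|_s^2\le C(\e+\|u\|_{s-1})^\gamma .
\]
We interpolate $H^{s-1}$ between $H^s$ and a negative Sobolev space containing $L^1$. Restoring homogeneity, we find a fixed $\gamma_0\in(0,1)$ such that, for all $u$,
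\[
\|\cL^nu\|_s\le Ct^{-1/2}\big(\e^{\gamma_0}\|u\|_s+\|u\|_{L^1}^{\gamma_0}\|u\|_s^{1-\gamma_0}\big).
\]
Young's inequality now yields
\begin{equation}\label{eq:half}
\|\cL^nu\|_s\le\tfrac12\|u\|_s+Ct^{-C}\|u\|_{L^1},\qquad\e^{\gamma_0}\le t\le1 .
\end{equation}

Let $\e^{\gamma_0/4}\le t\le1$ and $J=\lfloor\e^{-\gamma_0/4}\rfloor$. Write $n=n_1+\dots+n_J$ with $n_j\ge n/(4j^2)$. Each block is long enough for \eqref{eq:half}. We apply the blocks in the order $n_J,\dots,n_1$. Since $\cL$ contracts $L^1$,
\[
\|\cL^nu\|_s\le2^{-J}\|u\|_s+C\sum_{j\ge1}2^{-j}(j^2/t)^C\|u\|_{L^1}.
\]
This proves \eqref{eq:reg} for $t\le1$, with $\gamma=\gamma_0/5$. For $t>1$ we iterate it over blocks of duration between $1/3$ and $1$.
\end{proof}

The bound $\|\cL^nu\|_s\le C\|u\|_s$ for bounded $n\e^2$ also survives the conjugation. So does Lemma \ref{lem:disp}, because the conjugation moves points by $O(\e)$. The next two proofs use only these facts and Theorem \ref{th:reg}, and we write them for the original map.

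\begin{proof}[Proof of Theorem \ref{th:inv}]
\textbf{Step 1. Part \ref{it:A}.} Hypothesis $\mathbf A_2$ says that $E\cL^{(1)}E=0$. Put
\[
\varphi_t=\cP_tu,\qquad U_t^1=\cR\cL^{(1)}\varphi_t,\qquad U_t^2=\cR(\cL^{(2)}\varphi_t+\cL^{(1)}U_t^1),\qquad U_t=\varphi_t+\e U_t^1+\e^2U_t^2 .
\]
By \eqref{eq:gen}, both $\cL U_t-U_t$ and $U_{t+\e^2}-U_t$ equal $\e^2\cA^*\varphi_t$ up to $O(\e^3\|u\|_{s'})$ in $H^s$, for a suitable $s'$. With \eqref{eq:gap}, the sequence $\tilde u_k=U_{k\e^2}+\cL_0^ku^\perp$ thus satisfies
\[
\|\tilde u_0-u\|_s\le C\e\|u\|_{s'},\qquad\|\cL\tilde u_k-\tilde u_{k+1}\|_s\le C(\e^3+\e\theta^k)\|u\|_{s'} .
\]
Summing these errors with Theorem \ref{th:sob} gives $\|\cL^nu-\tilde u_n\|_s\le C\e\|u\|_{s'}$. This proves \ref{it:A}, since $\theta^n\le\e$. We let $s_0\ge1$ be an admissible $s'$ for $s=0$.

\textbf{Step 2. Part \ref{it:B}.} Letting $\e\to0$ in \eqref{eq:reg} and using \ref{it:A}, we recover the smoothing of the diffusion:
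\begin{equation}\label{eq:smooth}
\|\cP_tu\|_k\le C_k\|u\|_{L^1},\qquad t\ge t_0/4,\quad k\ge0 .
\end{equation}
Split $n=n'+n''$ into nearly equal parts, of durations $t'$ and $t''$. Then
\[
\cL^nu-\cP_tu=\cL^{n''}(\cL^{n'}u-\cP_{t'}u)+(\cL^{n''}-\cP_{t''})\cP_{t'}u .
\]
We apply \eqref{eq:reg} to the first term, and \ref{it:A} with \eqref{eq:smooth} to the second. This gives
\begin{equation}\label{eq:upgrade}
\|\cL^nu-\cP_tu\|_s\le C\|\cL^{n'}u-\cP_{t'}u\|_0+C\exp(-\e^{-\gamma})\|u\|_s+C\e\|u\|_{L^1}.
\end{equation}
By \ref{it:A}, the first term on the right is at most $C\e\|u\|_{s_0}$. This proves \ref{it:B}.

\textbf{Step 3. Part \ref{it:C}.} We estimate the same term differently. Let $\tau=j\e^2$ be the first grid time after $\e^{\gamma_1}$, where $\gamma_1>0$ is small. Put
\[
u'=\cL^ju,\qquad \mathsf N=\|u\|_{L^1}+\exp(-\e^{-\gamma_1/5})\|u\|_s .
\]
If $\gamma_1$ is small enough, \eqref{eq:reg} gives $\|u'\|_{s_0}\le C\e^{-1/2}\mathsf N$. So, by \ref{it:A},
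\[
\|\cL^{n'}u-\cP_{t'-\tau}u'\|_0\le C\e^{1/2}\mathsf N .
\]
It remains to bound $g=\cP_{t'-\tau}u'-\cP_{t'}u$, which is a function on $M$. For $\varphi\in\mathcal C^\infty(M)$ and a large fixed $k$,
\[
\Big|\int g\varphi\Big|=\Big|\int u\,\big(P_{t'-\tau}\varphi(X_j)-P_{t'}\varphi(X_0)\big)\Big|
\le C\|\varphi\|_k\int|u|\big(\tau+\operatorname{dist}(X_j,X_0)\big).
\]
By Lemma \ref{lem:disp} with $R=\tau^{1/4}$ and the Cauchy--Schwarz inequality, the last integral is at most $C\tau^{1/4}\mathsf N$. Thus $\|g\|_{-k}\le C\tau^{1/4}\mathsf N$, while $\|g\|_k\le C\mathsf N$ by \eqref{eq:smooth}. Hence $\|g\|_0\le C\tau^{1/8}\mathsf N$, and \eqref{eq:llt} follows from \eqref{eq:upgrade}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:long}]
By \eqref{eq:smooth}, $P_t^*$ is compact on $L^1(M)$ for $t>0$. A bounded positive strongly continuous semigroup of compact operators converges in norm to a projection onto its fixed vectors \cite[Chapter C-IV]{Na}. In part A, this and \eqref{eq:smooth} show that the $H^s$ norm of $\cP_t$, restricted to functions of zero integral, tends to zero. By \eqref{eq:norm} there is $n_*$, of order $\e^{-2}$, such that $\cL^{n_*}$ has norm at most $1/2$ on these functions.

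Together with Theorem \ref{th:sob}, this gives a fixed density $\rho_\e=\lim_n\cL^n1$ and the second bound in \eqref{eq:mix}. The first bound follows from \eqref{eq:norm} and
\[
\rho_\e-\rho=\cL^{n_*}(\rho_\e-\rho)+(\cL^{n_*}-\cP_{n_*\e^2})\rho .
\]
The differences $d_n=\cL^nu-\cP_{n\e^2}u$ have zero integral. So \eqref{eq:norm} and \eqref{eq:smooth} give
\[
\|d_{n+n_*}\|_s\le\tfrac12\|d_n\|_s+C\e\|u\|_{L^1},\qquad n\e^2\ge t_0 .
\]
This extends \eqref{eq:norm} and \eqref{eq:llt} to all $t\ge t_0$.

By density, $\cL^nu\to\rho_\e\int u$ in $L^1$ for every $u\in L^1$. Hence $\rho_\e$ is the only invariant density, and it is mixing. Let $\mathcal B$ be the set of points whose orbits do not equidistribute for it. Then $F_\e^{-1}\mathcal B=\mathcal B$, and Birkhoff's theorem gives $\vol\mathcal B=\int_{\mathcal B}\cL^n1\to\int_{\mathcal B}\rho_\e=0$.

For part B, choose $t\in[1,2]$ such that $\lambda\mapsto e^{t\lambda}$ is injective on the finitely many eigenvalues concerned. The operators $\cL^{\lfloor t\e^{-2}\rfloor}$ converge in norm to the compact operator $\cP_t$. Their spectra outside the circle of radius $e^{-Lt}$ therefore converge, with multiplicities.

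It remains to identify the logarithms. Let $\cL u=zu$, with $\|u\|_s=1$ and $|z|\ge e^{-L\e^2}$. Then $z^nu=\cP_{n\e^2}u+O(\e)$ uniformly for $1\le n\e^2\le2$. Along a subsequence, $u$ converges to a unit vector $u_*$ which is an eigenvector of every $\cP_{t'}$, $t'\in[1,2]$, with nonzero eigenvalue. Thus $\cA^*u_*=\lambda u_*$ for some $\lambda$, and $(ze^{-\lambda\e^2})^n\to1$ uniformly over the same range of $n$. This forces $\e^{-2}\log z\to\lambda$.
\end{proof}

\section{Estimates on Sobolev norms and on high frequencies}\label{sec:est}

Throughout this section $v=m$.

\subsection{Preliminaries}

Let $\Psi^k$ be the classical pseudodifferential operators of order $k$ on $\X$; we use their standard calculus \cite{Ta}. Covectors are written $(\xi,\eta)$, and $S$ is the unit cotangent bundle of $M$. For $B\in\Psi^k$, we denote by $\sigma(B)$ the \emph{restriction of the principal symbol to} $\{\eta=0,\ |\xi|=1\}=S\times\T$. The operators $K$, $\cL_0$ and $\cR$ act on functions on $S\times\T$, with $(x,\xi)$ frozen.

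All quantizations, extensions and divisions of symbols below are made by fixed continuous linear maps. We write $|B|$ for a sufficiently strong seminorm of $B$. For a symbol $a$ we write $|a|_*=\|a\|_{\mathcal C^q}$, where $q$ is large and fixed. We use four facts.

\begin{enumerate}[label=(P\arabic*),leftmargin=*]
\item If $B\in\Psi^k$ and $\sigma(B)=0$, then $B=B'\partial_y+B''$ with $B',B''\in\Psi^{k-1}$, since the principal symbol is divisible by $\eta$. Testing on rapidly oscillating functions of $x$ shows that $BE=0$ implies $\sigma(B)=0$, and that $EBE=0$ implies $\int\sigma(B)\dd y=0$.

\item Let $B\in\Psi^k$ have principal symbol $\mathbf q$. Since $F_0$ is a finite covering, $K^*BK\in\Psi^k$, with principal symbol
\begin{equation}\label{eq:KBK}
\sum_{T_xy'=y}p(x,y')\,\mathbf q\big(x,y',\ \xi+\eta\,\mathrm d_xT(x,y'),\ \eta T'(x,y')\big).
\end{equation}
In particular $\sigma(K^*BK)=\cL_0\sigma(B)$. Lifting the kernel of $B$ near the diagonal gives $\tilde B\in\Psi^k$ such that $KB-\tilde BK$ is smoothing and $\sigma(\tilde B)=K\sigma(B)$.

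\item The families $G^*BG$ and $(G^{-1})^*BG^{-1}$ are smooth in $\e$ with values in $\Psi^k$. We write
\[
(G^{-1})^*BG^{-1}=B+\e\dot B+\e^2\ddot B+O(\e^3|B|),\qquad\dot B=-\sm B-B\sm^* .
\]
The principal symbol of the left side is obtained by multiplying $\mathbf q$ by the Jacobian of $\Phi_\e$ and transporting it by the cotangent lift of $\Phi_\e$. Let $H_\sm$ and $H_{\mathsf b}$ be the lifts of $\sm$ and $\mathsf b$ to $T^*\X$. Then the principal symbols of $\dot B$ and $\ddot B$ are
\begin{equation}\label{eq:egorov}
-H_\sm\mathbf q+c_1\mathbf q\qquad\text{and}\qquad\tfrac12H_\sm^2\mathbf q-H_{\mathsf b}\mathbf q+c_2H_\sm\mathbf q+c_3\mathbf q,
\end{equation}
with fixed smooth functions $c_i$ on $\X$.

\item The Friedrichs quantization $\mathrm{Op}^+$ of symbols of order zero is linear and maps nonnegative symbols to nonnegative operators. It differs from a classical quantization by an operator of order $-1$ \cite[Chapter VII]{Ta}. Hence, if $B\in\Psi^{2s}$ has principal symbol $\mathbf q$,
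\begin{equation}\label{eq:garding}
|\ip{Bg}{g}|\le C\sup_{|(\xi,\eta)|=1}|\mathbf q|\ \|g\|_s^2+C|B|\,\|g\|_s\|g\|_{s-1}.
\end{equation}
\end{enumerate}

\subsection{Proof of Theorem \ref{th:sob}}

We need energies that are almost preserved by $K$, even though $T_x$ depends on $x$. Let $\ell\ge2$ be the degree of $T_x$. Taking $g=1$ in \eqref{eq:comm} shows that $\partial_y\cL_0(\mathrm d_xT)=0$. So
\[
\alpha=-\frac{\cL_0(\mathrm d_xT)}{\ell-1}
\]
is a one-form on $M$. We call $A\in\Psi^{2s}$ \emph{adapted} if it is symmetric, commutes with $\partial_y$, and has a principal symbol $\mathbf a$ with $\partial_\eta\mathbf a=\alpha\cdot\partial_\xi\mathbf a$ on $\{\eta=0\}$.

An adapted operator commutes with $E$. Since $E\sm E=0$, we get $E\dot AE=0$, and $\sigma(\dot A)$ has zero mean in $y$. We choose a symmetric corrector $B\in\Psi^{2s}$ and define the energy by
\begin{equation}\label{eq:corr}
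\sigma(B)=\cR\cL_0\sigma(\dot A),\qquad\mathcal E(u)=\ip{(A+\e B)u}{u}.
\end{equation}
For $s=0$ we use only $A=I$. Then $\dot A=\dv\sm$, and we take for $B$ the multiplication by $-h$.

\begin{lemma}[Energy identity]\label{lem:energy}
Let $s\ge1$ and let $A$ be adapted. Then
\begin{equation}\label{eq:energy}
\mathcal E(u_n)-\mathcal E(u_{n+1})=\ip{Ar_n}{r_n}+2\e\re\ip{(\dot A+B)Gu_n}{r_n}+\e^2\ip{(\ddot A+\dot B)u_n}{u_n}+e_n,
\end{equation}
where
\[
|e_n|\le C|A|\Big(\e\|r_n\|_s^2+\e^3\|u_n\|_s^2+\e\|w_{n+1}\|_{s-1}\big(\e\|w_{n+1}\|_{s-1}+\|r_n\|_s+\e\|u_n\|_s\big)\Big).
\]
For $s=0$ and $A=I$, the same holds without the terms containing $w_{n+1}$.
\end{lemma}

\begin{proof}
Write $u=u_{n+1}$ and $r=r_n$, so that $u_n=G^{-1}(Ku+r)$. We expand $\mathcal E(u_n)$ by (P3) and use $\ip{KAu}{r}=0$. Up to $O(|A|(\e\|r\|_s^2+\e^3\|u_n\|_s^2))$, the remainder $e_n$ equals
\[
\ip{Q_0u}{u}+2\re\ip{(AK-KA)u}{r}+\e\ip{Q_1u}{u},
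\]
where $Q_0=K^*AK-A$ and $Q_1=K^*(\dot A+B)K-B$. For $s=0$ and $A=I$, all three operators vanish. Let $s\ge1$.

\emph{First term.} By \eqref{eq:KBK}, the principal symbol of $Q_0$ vanishes at $\eta=0$. Its $\eta$-derivative there is
\[
\cL_0(\mathrm d_xT)\cdot\partial_\xi\mathbf a+(\ell-1)\partial_\eta\mathbf a=0 .
\]
So $Q_0=\partial_yQ'\partial_y+Q''$ with $Q'\in\Psi^{2s-2}$ and $Q''\in\Psi^{2s-1}$. Since $KE=K^*E=E$, we have $Q_0E=EQ_0=0$. Hence $Q''E=0$, and (P1) gives $Q''\in\Psi^{2s-2}\partial_y+\Psi^{2s-2}$. Therefore
\[
|\ip{Q_0u}{u}|=|\ip{Q_0u^\perp}{u^\perp}|\le C|A|\,\|\partial_yu\|_{s-1}^2 .
\]

\emph{Second term.} The function $\sigma(A)$ does not depend on $y$. By (P2) and (P1), $AK-KA$ belongs to $(\Psi^{2s-1}\partial_y+\Psi^{2s-1})K$, up to a smoothing operator. It also annihilates $Eu$. Applying it to $u^\perp$, we get
\[
\|(AK-KA)u\|_{-s}\le C|A|\,\|\partial_yu\|_{s-1}.
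\]

\emph{Third term.} By \eqref{eq:corr}, $\sigma(Q_1)=0$. So $Q_1=Q'\partial_y+Q''$, with new operators $Q',Q''\in\Psi^{2s-1}$. Also $EQ''E=EQ_1E=E\dot AE=0$. Thus $\ip{Q''u}{u}=\ip{Q''u^\perp}{u}+\ip{Q''Eu}{u^\perp}$, and
\[
|\ip{Q_1u}{u}|\le C|A|\,\|\partial_yu\|_{s-1}\|u\|_s .
\]
Since $\partial_yu=\e w_{n+1}$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:sob}]
Let $\nabla^\alpha=\mathrm d_x+\alpha\,\partial_y$ and $A=(1+(\nabla^\alpha)^*\nabla^\alpha-\partial_y^2)^s$. Its principal symbol is $(|\xi+\eta\alpha|^2+\eta^2)^s$, so it is adapted. It is also elliptic and positive definite, so $\ip{Ag}{g}$ and $\mathcal E(g)$ are both comparable to $\|g\|_s^2$. Lemma \ref{lem:energy} and Young's inequality give
\[
\mathcal E(u_{n+1})+\gamma\|r_n\|_s^2\le\mathcal E(u_n)+C\e^2\|u_n\|_s^2+C\e^2\|w_{n+1}\|_{s-1}^2 .
\]
For $s=0$ the last term is absent, and Gronwall's lemma proves \eqref{eq:sob}.

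Let $s\ge1$ and assume \eqref{eq:sob} at level $s-1$. By \eqref{eq:wsum}, for $N'\le N$,
\[
\e^2\sum_{n\le N'}\|w_n\|_{s-1}^2\le C\|u_0\|_s^2+C\e^2\sum_{n<N'}\|u_n\|_s^2 .
\]
We sum the energy inequality over $n<N'$ and apply Gronwall's lemma again. This gives both assertions at level $s$.
\end{proof}

\subsection{Proof of Theorem \ref{th:high}}

Theorem \ref{th:sob}, at levels $s$ and $s-1$, gives the following bounds. We use them repeatedly, together with $N\e^2\le1$ and the Cauchy--Schwarz inequality:
\begin{equation}\label{eq:apriori}
\|u_n\|_s^2+\sum_{k<N}\|r_k\|_s^2+\e^2\sum_{k\le N}\|w_k\|_{s-1}^2\le C,\qquad
\|u_n\|_{s-1}^2+\sum_{k<N}\|r_k\|_{s-1}^2\le C\vartheta^2 .
\end{equation}
Note also that $\e\le\vartheta\le C$.

\medskip\noindent\textbf{Step 1. The distribution of energy.} For $B\in\Psi^{2s}$ let $\mathsf I(B)=\e^2\sum_{n<N}\ip{Bu_n}{u_n}$. We show that there is a nonnegative measure $\nu$ on $S$, of mass at most $C$, such that
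\begin{equation}\label{eq:nu}
\mathsf I(B)=\iint\sigma(B)\dd\nu\dd y+O(\vartheta|B|).
\end{equation}

If $\sigma(B)=0$, then (P1) and \eqref{eq:apriori} give $\mathsf I(B)=O(\vartheta|B|)$. Next, by \eqref{eq:step} and (P3),
\[
\ip{Bu_n}{u_n}=\ip{K^*BKu_{n+1}}{u_{n+1}}+O\big(|B|(\e+\|r_n\|_s)\big).
\]
Summation gives $\mathsf I(B-K^*BK)=O(\e|B|)$. If $\sigma(B)$ has zero mean in $y$, it equals $\sigma(B'-K^*B'K)$ for an operator with $\sigma(B')=\cR\sigma(B)$. So $\mathsf I(B)=O(\vartheta|B|)$ in this case as well.

It remains to treat symbols that do not depend on $y$. Fix a smooth compactly supported $\phi_0\ge0$, equal to $1$ near zero. For $a\in\mathcal C^\infty(S)$ put
\begin{equation}\label{eq:ext}
\tilde a(x,\xi,\eta)=\phi_0(\eta/|\xi'|)\,a(x,\xi'/|\xi'|),\qquad\xi'=\xi+\eta\alpha .
\end{equation}
The functional $\nu(a)=\mathsf I(\Lambda^s\mathrm{Op}^+(\tilde a)\Lambda^s)$ is positive, hence a measure. By (P4) it satisfies \eqref{eq:nu}.

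\smallskip
We call a fixed smooth function $g$ on $S\times\T$ \emph{negligible} if there are $C,\gamma>0$ such that
\[
\iint|g|^2\dd\nu\dd y\le C\vartheta^\gamma
\]
for all admissible $\e$, $N$ and $u_0$. By \eqref{eq:nu} with $B=\Lambda^{2s}$, the theorem amounts to saying that the constant $1$ is negligible.

Negligible functions form an ideal. It is stable under $\partial_y$, because $\int|\partial_yg|^2\dd y\le C\int|g|\dd y$. It is also stable under $\cL_0$ and $\cR$, which are bounded on $H^1(\T)$ uniformly in $x$. The Sobolev inequality on $\T$ gives $\sup_y\nu(|g(\cdot,y)|^2)\le C\vartheta^\gamma$ for negligible $g$.

\medskip\noindent\textbf{Step 2. Confinement to the annihilator of the noise.} We show that $f(x,\xi,y)=\xi\cdot m(x,y)$ is negligible.

For $Z\in\Psi^{2s-1}$ let $\mathsf J(Z)=\e^2\sum_{n<N}\ip{Zw_n}{u_n}$. By \eqref{eq:apriori} and \eqref{eq:nu},
\begin{equation}\label{eq:J}
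|\mathsf J(Z)|\le C\,\mathsf I(Z\Lambda^{2-2s}Z^*)^{1/2}\le C\|\sigma(Z)\|_\infty+C\vartheta^{1/2}|Z| .
\end{equation}
We apply $Z$ to \eqref{eq:dstep} and pair the result with $Gu_n=Ku_{n+1}+r_n$. By (P3), the left side is
\[
\ip{Z(w_n+D_0u_n)}{u_n}+O\big(\e|Z|(1+\|w_n\|_{s-1})\big).
\]
The right side is
\[
\ip{K^*ZT'Kw_{n+1}}{u_{n+1}}+O(|Z|\,\|w_{n+1}\|_{s-1}\|r_n\|_s)+\e^{-1}\ip{Z\partial_yr_n}{Gu_n}.
\]
In the last term we write $Z\partial_y=\partial_yZ+[Z,\partial_y]$ and integrate by parts. The commutator has order $2s-1$, so this term is at most
\[
C|Z|\,\e^{-1}\|r_n\|_s\big(\|\partial_yGu_n\|_{s-1}+\|u_n\|_{s-1}\big)\le C|Z|\,\|r_n\|_s\big(\|w_n\|_{s-1}+\vartheta/\e\big).
\]
We multiply by $\e^2$ and sum over $n<N$. Shifting the index costs $O(\e|Z|)$, and we obtain
\[
\mathsf I(ZD_0)=\mathsf J(K^*ZT'K-Z)+O(\vartheta|Z|).
\]
Now $\sigma(D_0)=-i\partial_yf$. Put $\mathsf Tz=\cL_0(T'z)$. By \eqref{eq:nu} and \eqref{eq:J}, every smooth $z$ on $S\times\T$ satisfies
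\begin{equation}\label{eq:coh}
\Big|\iint z\,\partial_yf\dd\nu\dd y\Big|\le C\|z-\mathsf Tz\|_\infty+C\vartheta^{1/2}|z|_* .
\end{equation}

We apply this to almost fixed points of $\mathsf T$. The operator $\mathsf Uz=p\,Kz$ is a right inverse of $\mathsf T$, and its norm on $L^\infty$ is $\max p<1$. The adjoints in $L^2(\dd y)$ are $\mathsf U^*=\cL_0(p\,\cdot)$ and $\mathsf T^*=T'K$. Define
\[
\omega=\sum_{j\ge0}(\mathsf U^*)^j\partial_yf,\qquad g=(I-\mathsf T^*\mathsf U^*)\omega,\qquad z_0=(I-\mathsf U\mathsf T)g .
\]
The series converges in $\mathcal C^\infty$, by the contraction property established in the proof of Lemma \ref{lem:w}. We have $\mathsf Tz_0=0$. So $z=\sum_{j=0}^k\mathsf U^jz_0$ satisfies $z-\mathsf Tz=\mathsf U^kz_0$ and $|z|_*\le C^{k+1}$. Moreover,
\[
\int z\,\partial_yf\dd y=\int z_0\,\omega\dd y+O(\theta^k)=\int g^2\dd y+O(\theta^k).
\]
Hence \eqref{eq:coh} gives $\iint g^2\dd\nu\dd y\le C\theta^k+C^{k+1}\vartheta^{1/2}$. Choosing $k$ to be a small multiple of $\log(2+1/\vartheta)$ shows that $g$ is negligible.

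We now bound $f$ by $g$, with $(x,\xi)$ fixed. Write $\mathsf U^*\omega=\partial_y\phi+\lambda$, where $\lambda$ is a constant and $\phi$ has zero mean. Since $\omega=\partial_yf+\mathsf U^*\omega$, the function $e=f+\phi-K\phi$ satisfies
\[
\partial_ye=g+\lambda(T'-1).
\]
Integrating over $\T$ gives $(\ell-1)\lambda=-\int g\dd y$. As $e$ has zero mean, $\|e\|_{H^1(\T)}\le C\|g\|_{L^2(\T)}$. Because $\cL_0f=0$, we have $\cL_0e=\cL_0\phi-\phi$, that is, $\phi=-\cR\cL_0e$. Therefore $\|f\|_{H^1(\T)}\le C\|g\|_{L^2(\T)}$, and $f$ is negligible.

It follows from \eqref{eq:nu} that $\e^2\sum_{n<N}\|Du_n\|_{s-1}^2=\iint(\partial_yf)^2\dd\nu\dd y+O(\vartheta)\le C\vartheta^\gamma$. Then \eqref{eq:wsum} improves the bound on $w_n$ in \eqref{eq:apriori} to
\begin{equation}\label{eq:wsmall}
\e^2\sum_{n\le N}\|w_n\|_{s-1}^2\le C\vartheta^\gamma .
\end{equation}

\medskip\noindent\textbf{Step 3. A Fokker--Planck inequality.} A vector field $V$ on $M$ lifts to $T^*M$, and so induces a vector field $\hat V$ on $S$. Put $\Gamma(a)=\int(\hat m_ya)^2\dd y$, and fix finitely many vector fields $W_i$ that span the tangent spaces of $S$. We show that every real $a\in\mathcal C^\infty(S)$ satisfies
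\begin{equation}\label{eq:FP}
\Big|\nu\Big(\frac12\int\hat m_y^2a\dd y-\hat V_0a+\mathcal Za\Big)\Big|\le C\|a\|_\infty+C\nu(\Gamma(a))^{1/2}+C\vartheta^\gamma|a|_* .
\end{equation}
Here $\mathcal Z=\sum_i\big(\int\hat m_y\beta_i(\cdot,y)\dd y\big)W_i$, for certain negligible functions $\beta_i$ that do not depend on $a$.

We quantize $|\xi'|^{2s}\tilde a$, with $\tilde a$ from \eqref{eq:ext}, take the symmetric part, and average over the rotations of $\T$. This gives an adapted operator $A$ with $\sigma(A)=a$. Let $\mathbf a$ be its principal symbol and $B$ its corrector.

We sum \eqref{eq:energy} over $n<N$. By \eqref{eq:garding} and \eqref{eq:apriori}, the two boundary terms and $\sum\ip{Ar_n}{r_n}$ are $O(\|a\|_\infty+\vartheta|a|_*)$. By \eqref{eq:wsmall}, $\sum|e_n|\le C\vartheta^\gamma|a|_*$. The mixed term is at most $C\big(\e^2\sum\|(\dot A+B)Gu_n\|_{-s}^2\big)^{1/2}$, to which (P3) and \eqref{eq:nu} apply. Hence
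\begin{equation}\label{eq:FP0}
\Big|\iint\sigma(\ddot A+\dot B)\dd\nu\dd y\Big|\le C\|a\|_\infty+C\Big(\iint\sigma(\dot A+B)^2\dd\nu\dd y\Big)^{1/2}+C\vartheta^\gamma|a|_* .
\end{equation}

We now compute these two symbols. In the computation, $c$ denotes a smooth function on $S\times\T$ and $\beta_i$ a negligible one. They may change at each occurrence, but they do not depend on $a$. We write $\mathcal O$ for a term bounded by $|a|_*\sum_i|\beta_i|$.

The field $H_\sm$ is the Hamiltonian field of $\xi\cdot m+\eta\mu$. So if $\mathbf q$ is homogeneous of degree $2s$, with restriction $q$ to $S\times\T$, then
\begin{equation}\label{eq:Hm}
H_\sm\mathbf q=\hat m_yq+\mu\,\partial_yq+c\,q-\partial_yf\;\partial_\eta\mathbf q\qquad\text{on }S\times\T .
\end{equation}
On $S\times\T$, $\partial_\eta\mathbf a$ is a first-order operator applied to $a$. By Step 2 and \eqref{eq:egorov}, both $H_\sm\mathbf a$ and $-\sigma(\dot A)$ therefore have the form
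\[
\hat m_ya+c\,a+\sum_i\beta_iW_ia .
\]
In local coordinates, with $a$ extended as a function homogeneous of degree zero, $\hat m_ya=m\cdot\partial_xa-\partial_xf\cdot\partial_\xi a$. We have $\cL_0m=0$. By \eqref{eq:comm}, $\cL_0\partial_xf=\cL_0\partial_y(pf\,\partial_xT)$, which is negligible. With a partition of unity and \eqref{eq:corr}, we obtain
\[
\sigma(B)=c\,a+\sum_i\beta_iW_ia .
\]
In particular, the right side of \eqref{eq:FP0} is bounded by that of \eqref{eq:FP}.

Next we apply \eqref{eq:Hm} to $H_\sm\mathbf a$ and to the principal symbol of $B$. With \eqref{eq:egorov} this gives
\begin{align*}
\sigma(\ddot A+\dot B)={}&\tfrac12\hat m_y^2a-\hat b_ya+\sum_i(\hat m_y\beta_i)W_ia\\
&+\partial_y(\xi\cdot b_y)\,\partial_\eta\mathbf a+\tfrac12\mu\,\partial_y(\hat m_ya)+c\,\hat m_ya+c\,a+\mathcal O .
\end{align*}
We integrate in $y$. The first term of the second line disappears, because $\mathbf a$ does not depend on $y$. The second takes the form $c\,\hat m_ya$ after an integration by parts. If $\varphi$ is a function on $M$, the lift of $\varphi\,m_y$ differs from $\varphi\,\hat m_y$ by $f$ times a vector field. So \eqref{eq:V0} gives
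\[
\int\hat b_ya\dd y=\hat V_0a+\int(c\,\hat m_ya+\mathcal O)\dd y .
\]
The integrals of $c\,\hat m_ya$, $c\,a$ and $\mathcal O$ against $\dd\nu\dd y$ are bounded by the right side of \eqref{eq:FP}. This proves \eqref{eq:FP}.

\medskip\noindent\textbf{Step 4. Brackets with the noise.} Let $g$ range over a bounded set of real functions in $\mathcal C^\infty(S)$, and let $0<\kappa\le1$. Take $a=\kappa^2(1-\cos(g/\kappa))$. Then $\|a\|_{\mathcal C^1}\le C\kappa$, $|a|_*\le C\kappa^{-C}$ and
\[
\int\hat m_y^2a\dd y=\cos(g/\kappa)\,\Gamma(g)+O(\kappa).
\]
So \eqref{eq:FP} yields
\begin{equation}\label{eq:norris}
\nu(\Gamma(g))\le C\big(\kappa+\kappa^{-2}\nu(g^2)+\kappa^{-C}\vartheta^\gamma\big).
\end{equation}

Now let $g$ be a negligible function on $S\times\T$. We apply \eqref{eq:norris} to each $g(\cdot,y')$, with $\kappa$ a small power of $\min(1,\vartheta)$. The nonnegative function $y\mapsto\nu\big((\hat m_yg(\cdot,y'))^2\big)$ then has integral at most $C\vartheta^\gamma$. It is also uniformly Lipschitz. Hence, with a smaller $\gamma$,
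\[
\sup_{y,y'}\nu\big((\hat m_yg(\cdot,y'))^2\big)\le C\vartheta^\gamma .
\]
Thus $\hat m_{y_0}g$ is negligible for each fixed $y_0$, and so is the function $\hat m_yg(\cdot,y)$. In particular the coefficients of $\mathcal Z$ are negligible, and we may delete $\mathcal Za$ from \eqref{eq:FP}.

\medskip\noindent\textbf{Step 5. Brackets with the drift, and conclusion.} Let $g\in\mathcal C^\infty(S)$ be real and negligible. Take $a=\kappa\,(\hat V_0g)\sin(g/\kappa)$. Then $\|a\|_\infty\le C\kappa$, $|a|_*\le C\kappa^{-C}$, and
\[
\hat V_0a=(\hat V_0g)^2\cos(g/\kappa)+O(\kappa),\qquad
|\hat m_ya|+|\hat m_y^2a|\le C\kappa+C\kappa^{-1}\big(|\hat m_yg|+|\hat m_y^2g|\big).
\]
By Step 4, $\hat m_yg$ and $\hat m_y^2g$ are negligible. So \eqref{eq:FP} gives $\nu((\hat V_0g)^2)\le C\kappa+C\kappa^{-C}\vartheta^\gamma$. Choosing $\kappa$ as before shows that $\hat V_0g$ is negligible.

For a vector field $W$ on $M$, let $f_W(x,\xi)=\xi\cdot W(x)$. On $S$ we have $\hat Vf_W=f_{[V,W]}+c\,f_W$ with $c$ smooth. By Step 2, each $f_{m_y}$ is negligible. By induction, so is $f_W$ for every $W\in\bigcup_k\mathbf V^{(k)}$. By $\mathbf A_3$ and compactness, the sum of the squares of finitely many of these functions is positive on $S$. Hence $1$ is negligible, which proves Theorem \ref{th:high}.\qed

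\appendix
\section{Proof of technical lemmas}

\subsection{Proof of Lemma \ref{lem:normal}}

Let $\Xi_\e$ be the time-$\e$ map of the vector field $-\chi$, which is tangent to $M$. By \eqref{eq:gordin}, the map $\Xi_\e F_\e\Xi_\e^{-1}$ has slow velocity $v+\chi-K\chi=m$.

We check that $\cA$ is unchanged. For $\varphi\in\mathcal C^\infty(M)$, the function $\cA^*\varphi$ is the only $\varphi'\in\mathcal C^\infty(M)$ for which there is a smooth family $U_\e$ with
\[
U_0=\varphi,\qquad(\cL_\e-I)U_\e=\e^2\varphi'+O(\e^3).
\]
Indeed, the equation at order $\e$ determines $\partial_\e U_\e|_{\e=0}$ to be $\cR\cL^{(1)}\varphi$, up to a function of $x$. The equation at order $\e^2$ is solvable exactly when its $y$-average holds, and $E\cL^{(1)}E=0$. This characterization is invariant under the conjugation.

Now let $v=m$. Since $\cL_0m=0$, we have $\cL^{(1)}\varphi=\cL_0\sm^*\varphi=-\varphi\,\cL_0\dv\sm$. Hence $\cR\cL^{(1)}\varphi=h\varphi$. Taking adjoints in \eqref{eq:gen} gives, for $g\in\mathcal C^\infty(M)$,
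\[
\cA g=\int\big(\tfrac12\sm^2g+\mathsf bg+h\,\sm g\big)\dd y
=\int\big(\tfrac12m_y^2g+\tfrac12\mu\,\partial_y(m_yg)+b_yg+h\,m_yg\big)\dd y .
\]
An integration by parts in $y$ gives \eqref{eq:squares} and \eqref{eq:V0}.\qed

\subsection{Proof of Lemma \ref{lem:w}}

By \eqref{eq:comm}, $K^*\partial_y(pr_n)=\partial_yK^*r_n=0$. Applying $K^*p$ to \eqref{eq:dstep} therefore gives
\begin{equation}\label{eq:wrec}
w_{n+1}=K^*\big(p\,G(w_n+Du_n)\big)+\e^{-1}K^*\big((\partial_yp)\,r_n\big).
\end{equation}
Order the derivatives $\nabla_x^i\partial_y^l$, $i+l\le s-1$, first by $i+l$ and then by $i$. By \eqref{eq:comm},
\[
\nabla_x^i\partial_y^lK^*(pg)=K^*\big(p^{l+1}\nabla_x^i\partial_y^lg+\text{earlier derivatives of $g$ with smooth coefficients}\big).
\]
This system is triangular, and its diagonal terms have $L^2$ norm at most $\max p<1$. So $g\mapsto K^*(pg)$ is a strict contraction for a norm $\sum\lambda_{i,l}\|\nabla_x^i\partial_y^lg\|_{L^2}$ whose positive weights decrease fast enough. This norm is equivalent to $\|\cdot\|_{s-1}$, and $G$ has norm $1+O(\e)$ for it. Iterating \eqref{eq:wrec} proves \eqref{eq:w}. Young's convolution inequality then gives \eqref{eq:wsum}.\qed

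\subsection{Proof of Lemma \ref{lem:disp}}

Let $\varphi\in\mathcal C^\infty(M)$ be real, let $1\le\lambda\le1/\e$, and put $\Theta=e^{-\lambda\varphi}(1+\e h)$. Pointwise,
\[
G\Theta=e^{-\lambda\varphi}\big(1+\e\lambda\,m_y\varphi+\e(h-\dv\sm)+O(\e^2\lambda^2)\big).
\]
We have $\cL_0m=0$ and $\cL_0(h-\dv\sm)=h$. Hence $\cL\Theta\le(1+C\e^2\lambda^2)\Theta$. By positivity of $\cL$,
\[
\int e^{\lambda(\varphi(X_n)-\varphi(X_0))}\dd\vol\le2\int e^{\lambda\varphi}\cL^n\Theta\dd\vol\le Ce^{C\lambda^2t}.
\]
We take $\lambda=t^{-1/2}$ and apply Markov's inequality, with $\pm\varphi$ running over the coordinates of an embedding of $M$ in a Euclidean space.\qed

\end{document}
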